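\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SUB}{\mathrm{SUB}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\tr}{tr}

\title{Hiding the Twist from a Circuit: Cliques, Constant Depth,\\ and the Number of Variables on Ordered Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of constant-depth circuits which detect a $k$-clique in an $h$-uniform hypergraph on $n$ vertices. For graphs, Rossman~(2008) proved the lower bound $n^{k/4}$, and Amano~(2010) showed that the random graphs behind this bound cannot give substantially more. We raise the bound to $n^{\lceil k/2\rceil-o(1)}$. For all $k>h\geq4$ we settle the problem: size $n^{k-o(1)}$ is necessary, so exhaustive search has the optimal exponent. It follows that exactly $k$ first-order variables are needed to define $k$-cliques in these hypergraphs, even with a linear order or any other built-in relations. We also prove that detecting a hypercube $Q$ requires size $n^{\Theta(\tw(Q))}$, although Rosenthal~(2021) showed that $n^{o(\tw(Q))}$ suffices on average. Our proofs combine a Robber strategy with a randomly twisted Cai--F\"urer--Immerman construction.
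\end{abstract}

\section{Introduction}

A clique on $k$ vertices can be found by trying all $k$-tuples. For fixed $k$, this gives a circuit of depth two and size $O(n^k)$, and a first-order sentence with $k$ variables. Whether one can do better has been asked in both settings for about four decades. Without an order, $k$ variables are clearly necessary. The question of how many variables are needed on \emph{ordered} structures goes back to Immerman~\cite{Immerman}, cf.\ the survey~\cite{Dawar}. It is closely tied to the question about circuits, since a sentence with $\ell$ variables yields constant-depth circuits of size $O(n^\ell)$.

The first lower bounds, due to Lynch~\cite{Lynch} and Beame~\cite{Beame90}, have exponents which decay with the depth. Rossman~\cite{Rossman08} proved the bound $\omega(n^{k/4})$ for every constant depth. Amano~\cite{Amano} extended the method to $h$-uniform hypergraphs, where it gives an exponent of the form $c_hk$ with $c_h<1$ and $c_h\to1$ as $h\to\infty$. He also constructed circuits of size $n^{k/4+O(1)}$ for the Erd\H{o}s--R\'enyi graphs used by Rossman. A better bound therefore needs different inputs. To our knowledge, none of these leading constants has been improved since, cf.~\cite{LRR,Rossman18}.

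Our first result determines the exponent for every $h\geq4$. For these $h$, it proves the constant-depth case of the hyperclique hypothesis from fine-grained complexity~\cite{LVW}. All our lower bounds hold up to depth $o(\log n/\log\log n)$.

\begin{theorem}\label{thm:hyper}
Let $k>h\geq4$. Constant-depth circuits which decide whether an $h$-uniform hypergraph on $n$ vertices contains a $k$-clique have size at least $n^{k-o(1)}$.
\end{theorem}

For $h\in\{2,3\}$ we do not determine the exponent. For graphs, however, we double Rossman's bound, which shows that the worst case is harder than the Erd\H{o}s--R\'enyi case for all large $k$.

\begin{theorem}\label{thm:graph}
Let $k>h$. Constant-depth circuits which decide whether an $h$-uniform hypergraph on $n$ vertices contains a $k$-clique have size at least
\[
n^{\lceil k/2\rceil-o(1)}\quad\text{if }h=2,
\qquad\text{and}\qquad
n^{\lfloor(2k+1)/3\rfloor-o(1)}\quad\text{if }h=3.
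\]
\end{theorem}

In logical terms, the error term disappears.

\begin{corollary}\label{cor:logic}
Let $k>h\geq2$. Consider first-order logic with a linear order, or with any other built-in relations. The least number of variables of a sentence defining the existence of a $k$-clique in finite $h$-uniform hypergraphs is exactly $k$ if $h\geq4$. It is at least $\lfloor(2k+1)/3\rfloor$ if $h=3$ and at least $\lceil k/2\rceil$ if $h=2$.
\end{corollary}

For an arbitrary pattern graph $P$, the coloured subgraph problem $\SUB(P)$ has constant-depth circuits of size $O(n^{\tw(P)+1})$~\cite{Amano,LRR}. Li, Razborov, and Rossman~\cite{LRR} proved a lower bound with exponent $\Omega(\tw(P)/\log\tw(P))$. In line with a conjecture of Marx~\cite{Marx}, one expects the exponent to be $\Theta(\tw(P))$. The hypercubes $Q_d$ are a test case. Their treewidth is $\Theta(2^d/\sqrt d)$, but Rosenthal~\cite{Rosenthal} showed that the exponent for the random inputs of~\cite{LRR} is only $\Theta(2^d/d)$. We show that they are not counterexamples.

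\begin{theorem}\label{thm:cube}
Let $d\geq2$. Constant-depth circuits for $\SUB(Q_d)$ with colour classes of size $n$ have size at least $n^{(\tw(Q_d)+1)/6-o(1)}$.
\end{theorem}

Our proofs share the use of twisted gadgets and of a Robber strategy with the argument by which Fluck, Seppelt, and Spitzer~\cite{FSS} separate homomorphism indistinguishability relations, building on~\cite{CFI,DR,Roberson,Neuen}. They take a Cai--F\"urer--Immerman (CFI) construction over the pattern. Homomorphisms from the pattern detect whether it is twisted, but the twist can be placed anywhere. A winning strategy for Robber in a searching game then keeps the twist away from whatever a formula inspects. Their argument moves the twist by isomorphisms, which neither an order nor a circuit respects.

We work with near-equality of probability distributions. Our CFI construction works over a large cyclic group, as for instance in~\cite{Rossman25}, and its twists are computed from random labels. The total twist vanishes exactly if the labels satisfy a system of linear equations. We plant one solution of this system. As long as a gate depends on too few of the planted labels to check an equation, these labels look random to it. A Robber strategy leads us from the output to a gate which depends on many labels but can check few equations. Any one gate is very unlikely to do so, and hence there must be many gates.

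Two further ingredients come from earlier work. The first is the analysis of a circuit through the planted variables on which its gates depend, including the use of the switching lemma and the treatment of unbounded fan-in. It is adapted from~\cite{Rossman08,LRR}. The second is the verification of a linear equation through a sum of squares, which goes back to Behrend~\cite{Behrend}. It was used to reduce $k$-SUM to $k$-clique~\cite{ALW} and edge-weighted cliques to $4$-uniform hypercliques~\cite{ABDN}. The gain over earlier circuit lower bounds has a simple source. In a sparse random graph, \emph{every} planted edge is an unlikely event, and each one weakens the bound. In our instances, the bound is weakened only by complete equations.

\section{Preliminaries}

\paragraph{Notation.}
We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$. The restriction of a tuple $x\in[n]^V$ to $\sigma\subseteq V$ is $x|_\sigma$. Patterns are fixed, and constants in asymptotic notation may depend on them.

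Let $f$ be a function defined on all subsets of a finite set $\Sigma$. An element $\sigma\in\Sigma$ is \emph{relevant} for $f$ if $f(Z)\neq f(Z\cup\{\sigma\})$ for some $Z$. The set of relevant elements is $\rel(f)$, and $f(Z)=f(Z\cap\rel(f))$ for all $Z$. We say that $f$ \emph{sees} $H\subseteq\Sigma$ if every element of $H$ is relevant for the restriction of $f$ to the subsets of $H$. In particular, $f$ sees $\rel(f)$. This gives the first part of the next observation, and the second part is immediate.

\begin{observation}\label{obs:rel}
If $g(Z)$ is determined by $f(Z)$, then $f$ sees $\rel(g)$. If $g(Z)$ is determined by $f_1(Z)$ and $f_2(Z)$, then $\rel(g)\subseteq\rel(f_1)\cup\rel(f_2)$.
\end{observation}

\paragraph{Hypergraphs and Patterns.}
A \emph{pattern} is a connected hypergraph $P=(V,E)$ with at least one edge, all of whose edges have size at least two. We always write $k=|V|$. An instance of $\SUB(P)$ of order $m$ has a colour class of $m$ vertices for each $v\in V$. For every $e\in E$ and every choice of one vertex from each class $v\in e$, an input bit states whether these vertices form an edge. The task is to decide whether there is a \emph{colourful copy} of $P$, that is, a choice of one vertex from every class such that all $|E|$ corresponding edges are present.

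A \emph{$k$-clique} in an $h$-uniform hypergraph is a set of $k$ vertices all of whose $h$-subsets are edges. Let $K_k^h$ be the complete $h$-uniform hypergraph on $k>h\geq2$ vertices. In an instance of $\SUB(K_k^h)$, no edge contains two vertices of one class, so the $k$-cliques are exactly the colourful copies. By fixing inputs to $0$, a circuit for $k$-clique on $n$ vertices therefore becomes a circuit for $\SUB(K_k^h)$ of order $\lfloor n/k\rfloor$.

\paragraph{Circuits.}
A circuit consists of input nodes, which carry input bits or constants, negation gates, and conjunction and disjunction gates of unbounded fan-in. Its \emph{size} is the number of nodes. Wires are not counted. We say that $\SUB(P)$ has \emph{exponent at least $t$} if the following holds for every $\varepsilon>0$ and every depth bound in $o(\log m/\log\log m)$: for all large $m$, every circuit within this depth bound which solves the instances of order $m$ has size greater than $m^{t-\varepsilon}$.

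A \emph{$p$-random restriction} independently leaves each variable free with probability $p$ and otherwise assigns it a uniformly random bit. We use H\aa stad's switching lemma in its form for decision trees.

\begin{lemma}[\cite{Hastad}, cf.~\cite{Beame94}]\label{lem:switch}
There is a constant $\gamma\geq1$ such that, for every DNF or CNF $f$ of width $s$ and every $\ell\geq1$, a $p$-random restriction of $f$ has decision tree depth at least $\ell$ with probability at most $(\gamma ps)^\ell$.
\end{lemma}

\paragraph{Treewidth and Robber.}
Robber escapes from $\tw(G)$ cops in the cops-and-robber game on a graph $G$. His strategy can be given in the following form.

\begin{lemma}[{\cite[Theorem~1.4]{ST}}]\label{lem:haven}
For every graph $G$, one can assign to each $X\subseteq V(G)$ with $|X|\leq\tw(G)$ the vertex set $\beta(X)\neq\emptyset$ of a component of $G-X$ such that $X\subseteq Y$ implies $\beta(Y)\subseteq\beta(X)$.
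\end{lemma}

\section{CFI Constructions with Random Twists}\label{sec:cfi}

This section describes the hard instances and the game which measures their hardness. Both are specified by a system of linear equations whose unknowns sit on small sets of vertices of the pattern. The proofs omitted here are given in Appendix~\ref{app:cfi}.

\begin{definition}\label{def:scheme}
Let $P=(V,E)$ be a pattern. Let $\Sigma$ be a family of non-empty subsets of $V$, called \emph{sites}, and let $M\in\Z^{\Sigma\times\Sigma}$ be symmetric and positive semidefinite of rank $r\geq1$. For $H\subseteq\Sigma$, let $V(H)$ be the union of the sites in $H$, and let $\nu(H)$ be the dimension of the space of vectors in the real row space of $M$ which vanish outside $H$. The \emph{price} of $H$ is
\[
\pi(H)=|V(H)|-\frac kr\,\nu(H).
\]
We call $(\Sigma,M)$ a \emph{scheme} for $P$ if
\begin{enumerate}
\item[(S1)] whenever $M_{\sigma\sigma'}\neq0$, some edge of $P$ contains $\sigma\cup\sigma'$, and
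\item[(S2)] $\pi(H)>0$ for all $H$ with $\emptyset\neq H\neq\Sigma$.
\end{enumerate}
\end{definition}

Thus $\nu(H)$ counts the independent consequences of the system $Ma=0$ which mention only sites in $H$. For the rest of this section, we fix a scheme.

\subsection{From Labels to Twists}

Let $n$ be large and $D=\lceil\sqrt{\log n}\rceil$. Let $N$ be the least positive integer with $(2N+1)^{rD}\geq4n^k$. We put
\[
\Lambda=\{-N,\dots,N\}^D
\qquad\text{and}\qquad
q=1+DN^2\sum_{\sigma,\sigma'}|M_{\sigma\sigma'}|.
\]
By minimality, $2N+1\leq3(4n^k)^{1/(rD)}$. Hence
\begin{equation}\label{eq:param}
|\Lambda|^r\geq4n^k,\qquad|\Lambda|=n^{k/r+o(1)},\qquad q=n^{o(1)}.
\end{equation}

A \emph{cell} is a pair $(\sigma,y)$ with $\sigma\in\Sigma$ and $y\in[n]^\sigma$. A \emph{labelling} $w$ assigns an element of $\Lambda$ to every cell. Each $x\in[n]^V$ selects the cells $(\sigma,x|_\sigma)$, one for every site. We write $w[x]\in\Lambda^\Sigma$ for the tuple of their labels and regard it as a matrix with rows indexed by $\Sigma$ and with $D$ columns.

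For each ordered pair of sites with $M_{\sigma\sigma'}\neq0$, use (S1) to fix an edge $e(\sigma,\sigma')\supseteq\sigma\cup\sigma'$. The \emph{twist} of $e\in E$ at $y\in[n]^e$ is
\[
\tau_e(y)=\sum_{(\sigma,\sigma'):\ e(\sigma,\sigma')=e}M_{\sigma\sigma'}\,\bigl\langle w(\sigma,y|_\sigma),\,w(\sigma',y|_{\sigma'})\bigr\rangle.
\]

\begin{definition}\label{def:host}
The instance $G(w)$ of $\SUB(P)$ is defined as follows. The colour class of $v\in V$ consists of all pairs $(i,o)$, where $i\in[n]$ and $o$ assigns to each edge $e\ni v$ an element $o(e)\in\Z/q\Z$ such that $\sum_{e\ni v}o(e)=0$. For $e\in E$, vertices $(y_v,o_v)$ from the classes $v\in e$ form an edge if
\[
\sum_{v\in e}o_v(e)\equiv\tau_e(y)\pmod q.
\]
\end{definition}

The colour classes do not depend on $w$ and have size $n^{1+o(1)}$. An input bit belonging to $e$ depends on at most $|\Sigma|$ cells, all of whose sites are contained in $e$. As usual for CFI constructions, only the total twist matters. Here the total twist is a positive semidefinite quadratic form in the labels, which leads to the following.

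\begin{lemma}\label{lem:copy}
The instance $G(w)$ contains a colourful copy of $P$ if and only if $Mw[x]=0$ for some $x\in[n]^V$.
\end{lemma}

\subsection{Planting a Copy}

Let $K=\{a\in\Lambda^\Sigma\mid Ma=0\}$. In the \emph{planted experiment}, we choose a labelling $w$, a tuple $x\in[n]^V$, and an element $a\in K$ uniformly and independently. For $Z\subseteq\Sigma$, let $w^Z$ be obtained from $w$ by changing the label of $(\sigma,x|_\sigma)$ to $a_\sigma$ for every $\sigma\in Z$. Typically, a copy of $P$ appears only once all these labels have been changed.

\begin{lemma}\label{lem:and}
With probability at least $3/4-o(1)$, the instance $G(w^Z)$ contains a colourful copy of $P$ for $Z=\Sigma$ and for no other $Z\subseteq\Sigma$.
\end{lemma}

The next lemma takes over the role of the isomorphisms which move the twist. If $\nu(H)=0$, then the sites outside $H$ can compensate for the labels on $H$, and no event concerning the latter is much more likely than it is for uniform labels.

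\begin{lemma}\label{lem:density}
For all $H\subseteq\Sigma$ and uniformly in $b\in\Lambda^H$,
\[
\Pr[a|_H=b]\leq n^{k\nu(H)/r+o(1)}\,|\Lambda|^{-|H|}.
\]
\end{lemma}

\subsection{A Game on Sites}

The \emph{covering game with budget $t>0$} starts in position $\Sigma$. In position $H$, Cops names two sets of price less than $t$ whose union contains $H$, and Robber chooses one of them as the next position. Robber is caught in position $H$ if $V(H)$ is contained in an edge of $P$, and he wins if this never happens. Strategies for Cops correspond to the union sequences of~\cite{LRR}. We describe a winning strategy for Robber by the positions in which he is willing to stay.

\begin{definition}\label{def:refuge}
A \emph{refuge of order $t>0$} is a family $\cR$ of subsets of $\Sigma$ such that
\begin{enumerate}
\item[(R1)] $\Sigma\in\cR$,
\item[(R2)] if $H\in\cR$, then $V(H)$ is not contained in any edge of $P$, and
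\item[(R3)] if $H\in\cR$ and $H\subseteq H_1\cup H_2$ with $\pi(H_1),\pi(H_2)<t$, then $H_1\in\cR$ or $H_2\in\cR$.
\end{enumerate}
\end{definition}

\section{Circuit Lower Bounds}\label{sec:lower}

We first show that a Robber strategy gives a lower bound on circuit size. The theorems from the introduction then follow by choosing suitable schemes.

\subsection{From Refuges to Exponents}

\begin{theorem}\label{thm:main}
If some scheme for $P$ has a refuge of order $t$, then $\SUB(P)$ has exponent at least $t$.
\end{theorem}

The link between prices and circuits is the following lemma. Fix a constant $c$ and a depth bound in $o(\log n/\log\log n)$. We call a function $F$ of labellings \emph{shallow} if it is computed by a circuit within this depth bound which has size at most $n^c$ and at most $c\log n$ output bits, and each of whose input nodes is an arbitrary Boolean function of the labels of at most $c$ cells.

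\begin{lemma}\label{lem:see}
Let $F$ be shallow and $H\subseteq\Sigma$. In the planted experiment, the function $Z\mapsto F(w^Z)$ sees $H$ with probability at most $n^{-\pi(H)+o(1)}$, uniformly in $F$.
\end{lemma}

By a union bound, no gate of a circuit of size $n^{t-\varepsilon}$ is likely to see a set of price $t$ or more. By Lemma~\ref{lem:and}, the output is likely to see $\Sigma$. Read from the output towards the inputs, such a circuit would be a winning strategy for Cops. Complete proofs of Lemma~\ref{lem:see} and Theorem~\ref{thm:main} are in Appendix~\ref{app:lower}.

\subsection{Cliques}

For $h\geq4$, it suffices to impose a single equation on the pairs of vertices. Robber hides on a pair which neither of the two sets named by Cops contains.

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
Let $P=K_k^h$, let $\Sigma$ consist of all $2$-subsets of $V$, and let $M$ be the all-ones matrix. Two sites span at most $4\leq h$ vertices, so (S1) holds. The row space is spanned by the all-ones vector. Hence $\nu(H)=0$ and $\pi(H)=|V(H)|$ for all $H\neq\Sigma$, which gives (S2).

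We claim that $\{\Sigma\}$ is a refuge of order $k$. Condition (R1) is trivial, and (R2) holds as $k>h$. For (R3), let $H_1,H_2\neq\Sigma$ have price less than $k$. Then there are vertices $v_1\notin V(H_1)$ and $v_2\notin V(H_2)$, possibly equal. A site containing $v_1$ and $v_2$ lies in neither set, so $H_1\cup H_2\neq\Sigma$. Theorem~\ref{thm:main} completes the proof.
\end{proof}

For graphs, we place the unknowns on vertices. For $h=3$, we keep them on pairs and impose one equation at each vertex, as in a CFI construction over the complete graph.

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Let $P=K_k^h$. First let $h=2$. Take the singletons as sites and the all-ones matrix as $M$. Then (S1) holds, and $\pi(H)=|H|$ for $H\neq\Sigma$ gives (S2). Two sets of size less than $\lceil k/2\rceil$ cover at most $k-1$ sites. Since $k>2$, the family $\{\Sigma\}$ is a refuge of order $\lceil k/2\rceil$.

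Now let $h=3$, and let $\Sigma$ consist of all $2$-subsets of $V$. Let $B\in\Z^{V\times\Sigma}$ be the signed incidence matrix of an orientation of the complete graph, and put $M=B^{\mathsf T}B$. If $M_{\sigma\sigma'}\neq0$, then $\sigma$ and $\sigma'$ intersect, so (S1) holds. The row space of $M$ consists of the vectors $B^{\mathsf T}\varphi$ with $\varphi\in\mathbb R^V$, and $r=k-1$. Such a vector vanishes outside $H$ exactly if $\varphi$ is constant on each component of the graph $(V,\Sigma\setminus H)$. Therefore $\nu(H)$ is the number of these components minus one.

If $V(H)\neq V$, this graph is connected, so $\pi(H)=|V(H)|$. If $V(H)=V$ and $H\neq\Sigma$, then $\nu(H)\leq k-2$ and $\pi(H)>0$. This proves (S2). Put $t=\lfloor(2k+1)/3\rfloor$ and
\[
\cR=\{H\subseteq\Sigma\mid V(H)=V\text{ and }\pi(H)<t\}.
\]
Conditions (R1) and (R2) hold because $\pi(\Sigma)=0$ and $k>3$. Suppose that $H,H_1,H_2$ violate (R3), and write $A_i=V(H_i)$. Since $H_i\notin\cR$, we have $A_i\neq V$ and thus $|A_i|=\pi(H_i)\leq t-1$. Moreover $A_1\cup A_2=V$, so $j=|A_1\cap A_2|$ is at most $2t-2-k$.

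The sets $A_1\setminus A_2$ and $A_2\setminus A_1$ are non-empty, and no pair with one vertex in each of them belongs to $H$. Their union therefore lies in one component of $(V,\Sigma\setminus H)$. Hence $\nu(H)\leq j\leq k-2$, and
\[
\pi(H)\geq k-\frac{kj}{k-1}>k-j-1\geq2k+1-2t\geq t.
\]
This contradicts $H\in\cR$. In both cases, Theorem~\ref{thm:main} gives the claimed bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:logic}]
The obvious sentence has $k$ variables. Conversely, take a defining sentence with $\ell$ variables and fix the built-in relations on $[n]$. Introduce one node for every subformula and every assignment of the $\ell$ variables. Atoms become input bits or constants, and connectives and quantifiers become gates. The resulting circuits have constant depth and size $O(n^\ell)$. Theorems~\ref{thm:hyper} and~\ref{thm:graph} now bound $\ell$ from below.
\end{proof}

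\subsection{Hypercubes}

The hypercube $Q_d$ has vertex set $V=\{0,1\}^d$, and two vertices are adjacent if they differ in one coordinate. We take the singletons as sites and identify $\Sigma$ with $V$. For $H\subseteq V$, let $\mu(H)$ be the size of a largest matching between $H$ and $V\setminus H$. A weighted version of Huang's signed adjacency matrix~\cite{Huang} gives the following lemma, which is proved in Appendix~\ref{app:cube}.

\begin{lemma}\label{lem:cube}
For $d\geq2$, there is a scheme $(V,M)$ for $Q_d$ with $\pi(H)\geq\mu(H)/2$ for all $H\subseteq V$.
\end{lemma}

A cheap set can thus be sealed off by few cops, so Robber can follow his strategy from the treewidth game.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Put $t=(\tw(Q_d)+1)/6$ and let $\beta$ be as in Lemma~\ref{lem:haven}. For each $H$ with $\pi(H)<t$, K\H{o}nig's theorem and Lemma~\ref{lem:cube} give a set $X_H$ of fewer than $2t$ vertices which meets every edge between $H$ and $V\setminus H$. The set $\beta(X_H)$ is then contained in $H$ or disjoint from $H$. We show that
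\[
\cR=\{H\subseteq V\mid\pi(H)<t\text{ and }\beta(X_H)\subseteq H\}
\]
is a refuge of order $t$. Note that $\beta$ is defined on all sets of fewer than $6t$ vertices.

Condition (R1) follows from $\pi(V)=0$. For (R2), suppose that $H\in\cR$ and $|H|\leq2$. As $\tw(Q_d)\geq2$, we have $|X_H\cup H|<2t+2\leq6t$. The non-empty set $\beta(X_H\cup H)$ avoids $H$ but is contained in $\beta(X_H)\subseteq H$, a contradiction.

For (R3), let $H,H_1,H_2$ be as in that condition and choose $v\in\beta(X_H\cup X_{H_1}\cup X_{H_2})$. Then $v\in\beta(X_H)\subseteq H$, so $v\in H_i$ for some $i$. Since also $v\in\beta(X_{H_i})$, we obtain $\beta(X_{H_i})\subseteq H_i$, that is, $H_i\in\cR$. The claim follows from Theorem~\ref{thm:main}.
\end{proof}

\section{Outlook}

We determined the constant-depth exponent of $k$-clique, and the number of variables it needs on ordered structures, for hypergraphs of every uniformity $h\geq4$. For graphs and for $3$-uniform hypergraphs, gaps remain between our bounds and $k$. Schemes whose sites are singletons cannot close the gap for graphs: with any budget above $\lceil k/2\rceil$, Cops wins by repeatedly halving the position.

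It also remains open whether $\SUB(P)$ has exponent $\Omega(\tw(P))$ for all graphs $P$. The proof of Theorem~\ref{thm:cube} reduces this to a problem in linear algebra. It would be enough to find, for every connected graph, a scheme whose prices are at least a constant fraction of the matching numbers of the cuts. Our scheme for the hypercube relies on its many $4$-cycles, so graphs of large girth are the natural next case.

\appendix

\section{Material Omitted in Section~\ref{sec:cfi}}\label{app:cfi}

\subsection{Only the Total Twist Matters (Proof of Lemma~\ref{lem:copy})}

\begin{proof}
Call $\tau\in(\Z/q\Z)^E$ \emph{realisable} if there are elements $o_v(e)$, for $v\in e\in E$, with $\sum_{e\ni v}o_v(e)=0$ for all $v$ and $\sum_{v\in e}o_v(e)=\tau_e$ for all $e$. Summing all $o_v(e)$ in two ways shows that a realisable vector has sum zero.

The realisable vectors form a group. If distinct edges $e,e'$ share a vertex $v$, then the difference of their unit vectors is realised by $o_v(e)=1$, $o_v(e')=-1$, and zeros elsewhere. As $P$ is connected, these differences generate all vectors of sum zero. Hence a colourful copy whose first components form $x\in[n]^V$ exists if and only if $\sum_e\tau_e(x|_e)\equiv0\pmod q$.

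Let $z_1,\dots,z_D\in\Z^\Sigma$ be the columns of $w[x]$. Then
\[
\sum_{e\in E}\tau_e(x|_e)=\sum_{j=1}^Dz_j^{\mathsf T}Mz_j.
\]
Each summand on the right is non-negative, and the sum is less than $q$. It is therefore divisible by $q$ exactly if $z_j^{\mathsf T}Mz_j=0$ for all $j$. Since $M$ is positive semidefinite, this is equivalent to $Mz_j=0$ for all $j$.
\end{proof}

\subsection{Counting Solutions (Proofs of Lemmas~\ref{lem:and} and~\ref{lem:density})}

Both proofs use the same estimate. Projecting the row space of $M$ to the coordinates outside $H$ has a kernel of dimension $\nu(H)$. Thus $r-\nu(H)$ of the columns of $M$ outside $H$ are linearly independent. In a solution of $Ma=0$, the labels of the corresponding sites are determined by all other labels. Consequently, for every $b\in\Lambda^H$,
\begin{equation}\label{eq:count}
\bigl|\{a\in K\mid a|_H=b\}\bigr|\leq|\Lambda|^{|\Sigma|-|H|-r+\nu(H)}.
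\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:and}]
We have $w^\Sigma[x]=a\in K$, so $G(w^\Sigma)$ contains a copy by Lemma~\ref{lem:copy}. Fix $x$ and $a$. It remains to bound the probability over $w$ that $w^Z[x']\in K$ for some $Z\neq\Sigma$ and some $x'\in[n]^V$. We group the tuples $x'$ by the set $U=\{v\in V\mid x'_v=x_v\}$.

If $U=\emptyset$, then $w^Z[x']=w[x']$ for all $Z$. By~\eqref{eq:count} with $H=\emptyset$ and by~\eqref{eq:param}, these tuples together contribute probability at most $n^k|\Lambda|^{-r}\leq1/4$.

Now fix $U\neq\emptyset$ and $Z\neq\Sigma$, and put $H=\{\sigma\in Z\mid\sigma\subseteq U\}$. The tuple $w^Z[x']$ agrees with $a$ on $H$, and its other labels are independent and uniform. By~\eqref{eq:count} and~\eqref{eq:param}, the contribution of $U$ and $Z$ is at most
\[
n^{k-|U|}\,|\Lambda|^{\nu(H)-r}\leq n^{-|U|+k\nu(H)/r}.
\]
If $H=\emptyset$, the exponent is $-|U|<0$. Otherwise it is at most $-\pi(H)$, because $V(H)\subseteq U$, and this is negative by (S2). The number of pairs $U,Z$ is constant, so together they contribute $o(1)$.
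\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:density}]
Fix a basis of the kernel of $M$ consisting of $|\Sigma|-r$ integer vectors. For a sufficiently large constant $C_0$, all combinations of these vectors with integer coefficients of absolute value at most $N/C_0$ lie in $\{-N,\dots,N\}^\Sigma$. This gives at least $(2N+1)^{|\Sigma|-r}/C$ distinct vectors, for some constant $C$. The $D$ columns of an element of $K$ can be chosen independently, so $|K|\geq C^{-D}|\Lambda|^{|\Sigma|-r}$. Dividing~\eqref{eq:count} by this bound yields
\[
\Pr[a|_H=b]\leq C^D|\Lambda|^{\nu(H)-|H|}.
\]
The claim follows from $C^D=n^{o(1)}$ and~\eqref{eq:param}.
\end{proof}

\section{Material Omitted in Section~\ref{sec:lower}}\label{app:lower}

\subsection{Expensive Sets Are Rarely Seen (Proof of Lemma~\ref{lem:see})}

We begin with a standard consequence of the switching lemma.

\begin{lemma}\label{lem:junta}
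Let $c,\delta,L>0$ be constants. Consider a circuit of size at most $n^c$ and depth $\Delta=o(\log n/\log\log n)$ with at most $c\log n$ outputs, each of whose input nodes is a function of at most $c$ Boolean variables. Apply an $n^{-\delta}$-random restriction to these variables. For large $n$, with probability at least $1-n^{-L}$, the outputs together depend on at most $\log^2n$ variables.
\end{lemma}

\begin{proof}
Put $s=\lceil\log^2n\rceil$ and $p_0=1/(2\gamma s)$. We perform the restriction in $\Delta$ rounds with parameter $p_0$, followed by one round with parameter $p_1=n^{-\delta}p_0^{-\Delta}=n^{-\delta+o(1)}$.

Initially, all input nodes have decision trees of depth at most $s$. Suppose that after $i-1$ rounds this holds for all nodes of depth less than $i$. Then every gate of depth $i$ is expressible as a DNF or CNF of width $s$. By Lemma~\ref{lem:switch}, after round $i$ it has a decision tree of depth at most $s$, except with probability $2^{-s}$. Hence all outputs have such trees after $\Delta$ rounds, except with probability $n^c2^{-s}=n^{-\omega(1)}$.

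Fix an integer $\ell>2(L+1)/\delta$. After the last round, a given output has decision tree depth at least $\ell$ with probability at most $(\gamma p_1s)^\ell\leq n^{-L-1}$. If this happens to no output, then the outputs depend on at most $2^\ell c\log n\leq\log^2n$ variables. The total failure probability is at most $n^{-L}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:see}]
Let $\mathcal E$ be the event that $Z\mapsto F(w^Z)$ sees $H$. It depends only on $w$, $x$, and $a|_H$. Let $\theta$ be its probability when $a|_H$ is instead chosen uniformly from $\Lambda^H$, independently of $w$ and $x$. By Lemma~\ref{lem:density}, it suffices to prove
\begin{equation}\label{eq:null}
\theta\leq n^{-|V(H)|+o(1)}.
\end{equation}

Fix $\delta>0$ and put $p=n^{-\delta}$. Choose independent uniform labellings $w_0$ and $w_1$. Introduce a Boolean variable for every cell, which selects whether the cell takes its label from $w_0$ or from $w_1$. For fixed $w_0$ and $w_1$, this turns $F$ into a circuit as in Lemma~\ref{lem:junta}.

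Generate a $p$-random restriction by choosing a uniform assignment to all variables and, independently, a set $R$ of free cells which contains each cell with probability $p$. Let $w$ be the labelling selected by the assignment and $w'$ the one selected by its complement. Then $w$, $w'$, and $R$ are independent, and $w$ and $w'$ are uniform. Up to negating variables, the restricted circuit computes the function which maps $Y\subseteq R$ to the value of $F$ on the labelling that equals $w'$ on $Y$ and $w$ elsewhere. Let $I\subseteq R$ be the set of cells relevant for this function. By Lemma~\ref{lem:junta},
\[
\Pr\bigl[|I|>\log^2n\bigr]\leq n^{-k}.
\]

Now choose $x$ independently of everything else. Put $C_x=\{(\sigma,x|_\sigma)\mid\sigma\in H\}$ and $a_\sigma=w'(\sigma,x|_\sigma)$ for $\sigma\in H$. Then $\mathcal E$ has probability $\theta$. Conditioned on any values of $w$, $w'$, and $x$, we have $C_x\subseteq R$ with probability $p^{|H|}$. If both $\mathcal E$ and $C_x\subseteq R$ hold, then $C_x\subseteq I$.

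The tuple $x$ is independent of $I$, and $C_x$ determines $x|_{V(H)}$. So, given $I$, at most $|I|^{|H|}$ of the $n^{|V(H)|}$ equally likely values of $x|_{V(H)}$ satisfy $C_x\subseteq I$. Therefore
\[
p^{|H|}\,\theta\leq\Pr[C_x\subseteq I]\leq n^{-k}+(\log n)^{2|H|}\,n^{-|V(H)|}.
\]
This holds for every $\delta>0$ and all $n$ beyond a threshold which does not depend on $F$. Since $|V(H)|\leq k$, we obtain~\eqref{eq:null}.
\end{proof}

\subsection{How Robber Finds an Expensive Gate (Proof of Theorem~\ref{thm:main})}

\begin{proof}
Let $\cR$ be a refuge of order $t$. Suppose that, for some $0<\varepsilon<t$ and infinitely many $m$, a circuit of depth $o(\log m/\log\log m)$ and size at most $m^{t-\varepsilon}$ solves $\SUB(P)$ at order $m$. Choose $\eta>0$ with $(1-\eta)(t-\varepsilon/2)\geq t-\varepsilon$, and put $n=\lceil m^{1-\eta}\rceil$. The circuit has size at most $n^{t-\varepsilon/2}$ and depth $o(\log n/\log\log n)$. For large $m$, the colour classes of $G(w)$ have at most $m$ vertices. We fill them up with isolated vertices, in a way which does not depend on $w$, and run the circuit on $G(w)$.

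We attach a function $J_g$ of labellings to every node $g$. If $g$ is an input node or a negation gate, $J_g$ is its value. If $g$ is a disjunction with distinct children $g_1,\dots,g_s$, then $J_g$ is the least $j$ such that $g_j$ has value $1$, or $s+1$ if there is none. For a conjunction, we use the value $0$ instead. In each case, $J_g$ determines the value of $g$.

For a conjunction or disjunction $g$, the statement $J_g=j$ is a conjunction of children of $g$ and their negations, and each bit of $J_g$ is a disjunction of such statements. Every input bit of $G(w)$ depends on at most $|\Sigma|$ cells. Hence all $J_g$ are shallow, with a common constant $c$ and a common depth bound.

Run the planted experiment. From now on, we regard $J_g$ and the value $f_g$ of $g$ as functions of $Z\subseteq\Sigma$, evaluated at $w^Z$. By Lemma~\ref{lem:see}, the probability that some $J_g$ sees a set of price at least $t$ is at most
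\[
n^{t-\varepsilon/2}\cdot2^{|\Sigma|}\cdot n^{-t+o(1)}=o(1).
\]
For large $m$, we may therefore fix an outcome in which this does not happen and the event of Lemma~\ref{lem:and} holds. For this outcome, the output node $g$ has $\rel(f_g)=\Sigma$. Moreover, Observation~\ref{obs:rel} shows that
\begin{equation}\label{eq:cheap}
\pi(\rel(f))<t\quad\text{for every function $f$ which is determined by some $J_g$.}
\end{equation}

We prove by induction along the circuit that $\rel(f_g)\notin\cR$ for every node $g$. If $g$ is an input node, then all sites in $\rel(f_g)$ lie in a common edge of $P$, and (R2) applies. A negation gate has the same relevant sites as its child.

Let $g$ be a conjunction or disjunction with children $g_1,\dots,g_s$. For $0\leq j\leq s$, put $T_j=\rel(\min\{J_g,j+1\})$. The value $\min\{J_g,j+1\}$ is determined by $\min\{J_g,j\}$ and $f_{g_j}$, so
\[
T_j\subseteq T_{j-1}\cup\rel(f_{g_j})\qquad\text{for }j\in[s].
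\]
By~\eqref{eq:cheap}, all these sets have price less than $t$. We have $T_0=\emptyset\notin\cR$ by (R2), and $\rel(f_{g_j})\notin\cR$ by the induction hypothesis. Applying (R3) for $j=1,\dots,s$ in turn gives $T_s\notin\cR$. Since $\rel(f_g)\subseteq\rel(J_g)=T_s$, another application of (R3), with $H_1=H_2=T_s$, gives $\rel(f_g)\notin\cR$.

At the output node we obtain $\Sigma\notin\cR$, which contradicts (R1).
\end{proof}

\subsection{A Scheme for the Hypercube (Proof of Lemma~\ref{lem:cube})}\label{app:cube}

We need a theorem of Sinkhorn and Knopp~\cite{SK}: if a non-negative square matrix has positive diagonal entries, then alternately normalising its rows and columns converges to a doubly stochastic matrix. The idea of bounding a rank by scaling and comparing traces is taken from~\cite{BDWY}.

\begin{proof}
Put $\alpha_1=3$ and $\alpha_i=2$ for $1<i<d$. Then $\sum_{i<d}\alpha_i^2=2\alpha_d+1$ for a positive integer $\alpha_d$. With $\lambda=\alpha_d+1$, we have $\sum_{i\leq d}\alpha_i^2=\lambda^2$. Define a symmetric matrix $\Gamma\in\Z^{V\times V}$ by
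\[
\Gamma_{uv}=(-1)^{u_1+\dots+u_{i-1}}\,\alpha_i
\quad\text{if $u$ and $v$ differ exactly in coordinate $i$,}
\]
and by $\Gamma_{uv}=0$ if $u$ and $v$ are not adjacent.

Two vertices at distance two are joined by two paths of length two, and the products of the entries along these paths are negatives of each other. Hence $\Gamma^2=\lambda^2I$, and the product of the entries along any $4$-cycle is negative. As $\Gamma$ has trace zero, each of its eigenvalues $\pm\lambda$ has multiplicity $k/2$. Thus $M=\lambda I+\Gamma$ is positive semidefinite of rank $k/2$ and satisfies (S1). Its row space is the $\lambda$-eigenspace of $\Gamma$, and $\pi(H)=|H|-2\nu(H)$.

The $\lambda$-eigenvectors which vanish outside $H$ form a space of dimension $\nu(H)$. Changing the signs of the entries at vertices of odd weight turns them into $(-\lambda)$-eigenvectors which vanish outside $H$. The direct sum of these two spaces, restricted to $H$, lies in the kernel of the submatrix $\Gamma[V\setminus H,H]$. Therefore
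\[
\rk\Gamma[V\setminus H,H]\leq|H|-2\nu(H)=\pi(H).
\]

It remains to bound this rank from below, and we may assume that $\mu=\mu(H)\geq1$. A largest matching selects a $\mu\times\mu$ submatrix with non-zero diagonal. Let $0<\eta<1$. We apply the theorem of Sinkhorn and Knopp to the matrix of squared entries. It allows us to multiply the rows and columns of the submatrix by positive reals so that, in the resulting matrix $B$, the sum of the squares in each row and in each column lies between $1-\eta$ and $1+\eta$. Rank and signs are unchanged, and $\tr(BB^{\mathsf T})\geq(1-\eta)\mu$. In the sum
\[
\tr\bigl((BB^{\mathsf T})^2\bigr)=\sum_{u,u',v,v'}B_{uv}B_{u'v}B_{u'v'}B_{uv'},
\]
every non-zero term with $u\neq u'$ and $v\neq v'$ comes from a $4$-cycle and is negative. The other terms add up to at most
\[
\sum_u\Bigl(\sum_vB_{uv}^2\Bigr)^2+\sum_v\Bigl(\sum_uB_{uv}^2\Bigr)^2\leq2(1+\eta)^2\mu.
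\]
The Cauchy--Schwarz inequality for the non-zero eigenvalues of $BB^{\mathsf T}$ now yields
\[
\rk B\geq\frac{\bigl(\tr(BB^{\mathsf T})\bigr)^2}{\tr\bigl((BB^{\mathsf T})^2\bigr)}\geq\frac{(1-\eta)^2}{2(1+\eta)^2}\,\mu.
\]
Letting $\eta\to0$ gives $\pi(H)\geq\mu(H)/2$. Since $Q_d$ is connected, this also proves (S2).
\end{proof}

\end{document}
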